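\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalpha}{Theorem}
\newtheorem{coralpha}[thmalpha]{Corollary}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Semiconjugacy and rigidity for entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For entire functions $p$ and $q$, the composite functions $p\circ q$ and $q\circ p$ are semiconjugate and have essentially the same dynamics. We prove a converse. If two transcendental entire functions are semiconjugate, and one of them has an iterate of positive lower order, then suitable iterates have the form $p\circ q$ and $q\circ p$, up to lifting by one of five elementary types of maps. The same holds if the two functions are only holomorphically conjugate near one homoclinic orbit. As an application, the moduli of the multipliers on a single repeller determine such a function up to these operations and complex conjugation. These are transcendental counterparts of results of Inou, Medvedev--Scanlon and Pakovich.
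\end{abstract}

\tableofcontents

\section{Introduction}

The iterates $f^n$ of a transcendental entire function $f$ divide the plane into the \emph{Fatou set}, where they form a normal family, and its complement, the \emph{Julia set} $\mathcal J(f)$. A component of the Fatou set which is not eventually periodic is a \emph{wandering domain}. We refer to \cite{Ber93} for the general theory. A basic way of transferring information from one function to another is a \emph{semiconjugacy} from $f$ to $g$, that is, a nonconstant entire function $h$ with
\begin{equation}\label{eq:semi}
h\circ f=g\circ h .
\end{equation}

Two sources of semiconjugacies are classical, and both are tied to wandering domains. The first is the exchange of factors: $q$ is a semiconjugacy from $p\circ q$ to $q\circ p$. Bergweiler and Wang \cite{BW98} proved that the Julia sets and the wandering domains of these two composites correspond under $q$. In contrast, Fagella, Godillon and Jarque \cite{FGJ15} showed that $p\circ q$ may have wandering domains when neither factor has any, even in the Eremenko--Lyubich class $\mathcal B$ of functions with bounded singular set. The second source is lifting. For instance, $e^z$ is a semiconjugacy from $z+e^z$ to $we^w$, and Herman \cite{Her84} used lifts of this kind to construct wandering domains.

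It is natural to ask whether there are any other semiconjugacies. For polynomials they were described by Inou \cite{Ino11} and by Medvedev and Scanlon \cite{MS14}, using Ritt's decomposition theory \cite{Rit22}. For rational functions, Pakovich \cite{Pak16} reduced them to exchanges of factors and maps whose Galois closure has genus zero or one. These arguments depend on the finiteness of the degree. In the transcendental case, Bergweiler and Hinkkanen \cite{BH99} compared the Julia sets of $f$ and $g$, and showed that \eqref{eq:semi} has at most countably many solutions $h$. For $f=g$ the solutions have been determined for several classes of functions, see \cite{Bak58,Ng01} and the survey \cite{Kum26}. To our knowledge no general description of the solutions of \eqref{eq:semi} has been given.

Our first goal is to give one. Let $M(r,f)=\max_{|z|=r}|f(z)|$. We call $f$ \emph{slow} if every iterate of $f$ has lower order zero, that is,
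$$\liminf_{r\to\infty}\frac{\log\log M(r,f^n)}{\log r}=0\quad\text{for all }n\ge1 .$$
A function which is bounded on some unbounded connected set has lower order at least $1/2$. Thus no function in class $\mathcal B$ is slow. A map $\pi$ is \emph{elementary} if, up to composition with affine maps on both sides, it is one of
$$z^m,\qquad T_m(z),\qquad e^z,\qquad \cos z,\qquad \cos\sqrt z,$$
where $m\ge1$ and $T_m$ is the Chebyshev polynomial. We say that $\tilde g$ is a \emph{lift} of $g$ if $\pi\circ\tilde g=g\circ\pi$ for an elementary $\pi$. Finally, $a\in\C$ is a \emph{ramified value} of $g$ if all but finitely many solutions of $g(z)=a$ are multiple. A transcendental entire function has at most two ramified values.

\begin{thmalpha}\label{thm:A}
Let $f$ and $g$ be transcendental entire functions, not both slow, and let $h$ be a semiconjugacy from $f$ to $g$. Then there are $n\ge1$, entire functions $p,q$ and an elementary map $\pi$ such that
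$$h=\pi\circ q,\qquad f^n=p\circ q,\qquad g^n\circ\pi=\pi\circ(q\circ p).$$
If $g$ has no ramified value, one can take $\pi=\id$, so that $f^n=p\circ h$ and $g^n=h\circ p$.
\end{thmalpha}

We assume nothing about singular values, and no upper bound on the growth of $f$, $g$ or $h$. The map $\pi$ cannot be omitted, since no iterate of $z+e^z$ is periodic.

Our second goal is to show that a very small piece of common dynamics has the same effect. Two functions are conjugate near repelling fixed points as soon as the multipliers agree, so a fixed point is not enough. A \emph{homoclinic orbit} of $f$ is a set $\{z_j\}_{j\ge0}$, where $z_0$ is a repelling fixed point, $z_1\ne z_0$, $f(z_{j+1})=z_j$ and $z_j\to z_0$.

\begin{thmalpha}\label{thm:B}
Let $f$ and $g$ be transcendental entire functions, not both slow. Suppose that $\psi\circ f=g\circ\psi$ near a homoclinic orbit of $f$, where $\psi$ is holomorphic and nowhere locally constant near that orbit. Then there are $n\ge1$ and entire functions $p,q$ such that $p\circ q$ is a lift of $f^n$ and $q\circ p$ is a lift of $g^n$. If $f$ and $g$ have no ramified values, one can take $f^n=p\circ q$ and $g^n=q\circ p$.
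\end{thmalpha}

By a \emph{repeller} of $f$ we mean an infinite compact set $\Gamma=f(\Gamma)$ on which $f$ is expanding and topologically mixing, and which is the maximal invariant set in some neighborhood. For rigidity in terms of multipliers in the rational case, see \cite{JX23}.

\begin{coralpha}\label{cor:C}
Let $f$ and $g$ be transcendental entire functions, not both slow. Suppose that a repeller of $f$ and a repeller of $g$ are conjugate by a homeomorphism which preserves the moduli of the multipliers of periodic orbits. Then the conclusion of Theorem \ref{thm:B} holds, possibly after replacing $g(z)$ by $\overline{g(\bar z)}$. In particular, if $f$ and $g$ have no ramified values, then $f$ has a wandering domain if and only if $g$ has one.
\end{coralpha}

We do not know whether these results hold when both functions are slow. The hypothesis enters only through Lemma \ref{lem:dichotomy}.

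The main new tool is Theorem \ref{thm:rank}. It says that rapidly growing solutions of $B\circ u_1=\dots=B\circ u_N$, with $B$ entire, span a vector space whose dimension is bounded by an absolute constant. Applied to the branches of $f^n\circ h^{-1}$ or of $h\circ f^{-n}$, it provides a finite dimension which takes the place of the degree.

Section \ref{sec:prelim} collects known results. Theorem \ref{thm:rank} is proved in Section \ref{sec:rank}, Theorem \ref{thm:A} in Section \ref{sec:A}, and Theorem \ref{thm:B} and Corollary \ref{cor:C} in Section \ref{sec:B}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Growth of composite functions}

By Clunie's form of a lemma of P\'olya \cite{Clu70}, nonconstant entire functions $u,v$ satisfy
\begin{equation}\label{eq:polya}
M\big(\tfrac1{10}M(r/2,v),u\big)\le M(r,u\circ v)\le M\big(M(r,v),u\big)\quad\text{for large }r.
\end{equation}
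Write $\mu(r)=M(r,f)$, and $\mu^n$ for the iterates of $\mu$. If $f$ is transcendental then $\mu(2r)/\mu(r)\to\infty$, and induction gives
\begin{equation}\label{eq:iterates}
\mu^n(r/4)\le M(r,f^n)\le\mu^n(r)\quad\text{for large }r.
\end{equation}
For a nonconstant entire function $B$, the maximum principle gives
\begin{equation}\label{eq:max}
B(a)=B(b)\ \text{ and }\ |B(a)|=M(|a|,B)\quad\Longrightarrow\quad|b|\ge|a|.
\end{equation}
Note also that an isolated singularity of a holomorphic function $u$ is removable if $B\circ u$ is bounded near it. Indeed, $u$ then omits an open set, and it cannot have a pole.

\subsection{Other tools}

\begin{thm}[Gross \cite{Gro18}]\label{thm:gross}
A branch of the inverse of an entire function, holomorphic at $z_0$, can be continued along almost every ray from $z_0$.
\end{thm}

\begin{thm}[see \cite{Ber98}]\label{thm:normal}
Let $a_1,\dots,a_k\in\C$ be distinct, and let $\nu_1,\dots,\nu_k\in\mathbb N\cup\{\infty\}$ satisfy $\sum(1-1/\nu_i)>1$. The holomorphic functions on a domain whose $a_i$-points all have multiplicity at least $\nu_i$, for every $i$, form a normal family. Here $\nu_i=\infty$ means that $a_i$ is omitted.
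\end{thm}

A repeller is \emph{linear} if it is covered by conformal charts in which the transition maps and the dynamics are affine.

\begin{thm}[Sullivan \cite{Sul87}, see {\cite[Chapter 10]{PU10}}]\label{thm:sullivan}
A topological conjugacy between two nonlinear repellers which preserves the moduli of the multipliers extends near each point to a conformal or anticonformal map.
\end{thm}

We write $D(z,r)$ for the open disk with center $z$ and radius $r$.

\begin{lem}\label{lem:good}
Let $0<\eta<1$. Let $G$ be holomorphic with $|G|\le e^{\eta R}$ in $D(0,R-1)$, and suppose that $|G|\ge e^{-\eta R}$ at some point of $D(0,R/2)$. Call $\zeta\in D(0,R/8)$ \emph{good} for $G$ if
$$|G(\zeta)|\ge e^{-\sqrt\eta R}\qquad\text{and}\qquad|G'/G|\le10^{-5}\ \text{ on }D(\zeta,100).$$
For large $R$, the points which are not good have area at most $C\sqrt\eta R^2$, with $C$ absolute.
\end{lem}

\begin{proof}
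By the Poisson--Jensen formula, $G$ has at most $C\eta R$ zeros in $D(0,3R/4)$, and the integral of $|G'/G|+\big|\log|G|\big|/R$ over $D(0,R/2)$ is at most $C\eta R^2$. The points within distance $200$ of a zero have area $O(R)$. For the other points, apply the submean inequality to $|G'/G|$ and then Chebyshev's inequality.
\end{proof}

\section{The equation $B\circ u=B\circ v$}\label{sec:rank}

In this section $C$ and $c$ denote positive absolute constants, which may change from line to line.

\begin{thm}\label{thm:rank}
There is an absolute constant $d_0$ with the following property. Let $B$ be a nonconstant entire function, and let $u_1,\dots,u_N$ be linearly independent functions with $B\circ u_1=\dots=B\circ u_N$. Suppose that either
\begin{description}
\item[(a)] the $u_i$ are holomorphic in $\D$ and $\sup_{z\in\D}(1-|z|)^2\log|u_1(z)|=\infty$, or
\item[(b)] the $u_i$ are nonconstant entire functions.
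\end{description}
Then $N\le d_0$.
\end{thm}

Case (b) reduces to case (a) by precomposing with $\exp((1-z)^{-3})$, so we assume (a). We first select a disk on which no linear combination of the $u_i$ is too small. In it we find a long rectangle on which the $u_i$ differ by maps very close to rotations. These maps preserve $B$, and this forces some linear combination to be too small after all.

Playing the smallness of an auxiliary function against its growth is in the spirit of Steinmetz \cite{Ste80}. We also use Macintyre's approach to Wiman--Valiron theory \cite{Mac38}, Lyubich's way of counting inverse branches \cite{Lyu83}, and the quasiconformal construction of Fatou coordinates \cite{Shi00}.

\subsection{Symmetries close to the identity}

Let $\Phi$ be a nonconstant entire function. A \emph{symmetry} of $\Phi$ on a domain is a holomorphic function $\sigma$ on that domain with $\Phi\circ\sigma=\Phi$.

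\begin{lem}\label{lem:fatou}
There is an absolute constant $c_0\in(0,10^{-3})$ with the following property. Let $S\ge1/c_0$, and let $\alpha$ be a symmetry on $D(0,S)$ with $|\alpha(z)-z-1|\le c_0$. Then there is a univalent $\Psi$ on $D(0,S/3)$ with $\Psi(0)=0$, $|\Psi'-1|\le1/10$ and $\Psi(z+1)=\alpha(\Psi(z))$. Moreover, for every symmetry $\beta$ on $D(0,S)$ with $|\beta-\id|\le c_0S$ there is a real number $t$ such that
$$|\Psi^{-1}\circ\beta\circ\Psi(z)-z-t|\le Ce^{-cS}\quad\text{on }D(0,S/10).$$
\end{lem}

\begin{proof}
We have $|\alpha'-1|\le c_0$ on $D(0,S-1)$. Put $H(x+iy)=(1-x)iy+x\alpha(iy)$ for $0\le x\le1$ and $|y|\le S/2$, and extend $H$ to the square $|x|,|y|\le S/2$ by $H(z+1)=\alpha(H(z))$. Then $|H-\id|\le Cc_0S$, and the Beltrami coefficient of $H$ is $1$-periodic and $O(c_0)$. Extend this coefficient periodically, and by zero for $|y|>S/2$. The solution $w$ of the Beltrami equation fixing $0$ and $1$ commutes with $z+1$. By compactness of normalized quasiconformal maps, $w$ is uniformly close to a translation on every disk of radius one when $c_0$ is small. So $|w-\id|$ is at most a small multiple of $S$ on the square. By Cauchy's estimate, the holomorphic map $\Psi=H\circ w^{-1}$ has the stated properties.

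The function $P=\Phi\circ\Psi$ extends to a $1$-periodic function on $|\im z|<3S/10$. Let $m(y)=\max_{\im z=y}|P(z)|$. By the maximum principle $m$ has no local maximum, so it is strictly monotone for $y>0$ or for $y<0$. Let $D'$ be the disk $D(\pm iS/10,S/20)$ on that side.

Put $a=\Psi^{-1}\circ\beta\circ\Psi-\id$. Then $|a|\le2c_0S$ on $D(0,S/4)$, $|a'|\le1/10$ on $D(0,S/5)$, and $P(z+a(z))=P(z)$. Every disk of radius $2$ in $D'$ contains a point $z$ with $|P(z)|=m(\im z)$, and there $m(\im(z+a(z)))\ge m(\im z)$. It also contains a point with $|P(z+a(z))|=m(\im(z+a(z)))$, where the opposite inequality holds. Hence $\im a$ vanishes somewhere in each such disk. The gradient estimate for harmonic functions now gives
$$|\im a(z)|\le\tfrac12\sup_{D(z,20)}|\im a|\quad\text{whenever }D(z,20)\subset D'.$$
By iteration, $|\im a|\le Ce^{-cS}$ on the concentric disk of half the radius. So $a$ is within $Ce^{-cS}$ of a real constant on a disk of radius $S/80$. The two constants theorem extends this to $D(0,S/10)$.
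\end{proof}

The next lemma says that very small symmetries of a long rectangle are, up to a negligible error, real iterates of one of them.

\begin{lem}\label{lem:flow}
For every $\kappa>0$ there is $\theta>0$ such that the following holds for large $R$. Let $\Pi$ be a rectangle centered at $0$ with sides between $10$ and $2\theta R$, and let $\Pi'$ consist of its points at distance more than $3$ from the boundary. Let $\sigma_1,\dots,\sigma_k$ be symmetries on $\Pi$ with $|\sigma_j-\id|\le e^{-\kappa R}$, and suppose that $\max_j|\sigma_j-\id|\ge e^{-R^2}$ somewhere in $\Pi'$. Put $K=\lfloor e^{\kappa R/4}\rfloor$.

Then there are $\sigma\in\{\sigma_1,\dots,\sigma_k\}$ and $t_1,\dots,t_k\in[-3,3]$ such that, with $\Delta G=G\circ\sigma-G$, every holomorphic $G$ with $|G|\le e^R$ on $\Pi$ satisfies
\begin{equation}\label{eq:newton}
G\circ\sigma_j=\sum_{m<K}\binom{t_j}{m}\Delta^mG+O(e^{-R^3}),\qquad|\Delta^mG|\le e^{R-m\kappa R/2}
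\end{equation}
on $\Pi'$. Moreover, on $\Pi'$,
\begin{equation}\label{eq:parallel}
\sigma_j-\id=t_j(\sigma-\id)\big(1+O(e^{-\kappa R/2})\big)+O(e^{-R^3}).
\end{equation}
\end{lem}

\begin{proof}
Let $w_1$ be the given point of $\Pi'$, and let $\rho(x)$ be the maximum of $\max_j|\sigma_j-\id|$ on $|w-w_1|\le x$. Since $e^{-R^2}\le\rho\le1$ on $[0,1]$, there is $x\le1/2$ with $\rho(x+R^{-3})\le2\rho(x)$. Choose $\sigma$ and $w_2$ at which $\rho(x)$ is attained, and put $\gamma=\sigma(w_2)-w_2$. On $D(w_2,R^{-3})$ we have $|\sigma_j-\id|\le2|\gamma|$ for all $j$. Hence $|\sigma-\id-\gamma|\le c_0|\gamma|$ on $D(w_2,cR^{-3})$.

Apply Lemma \ref{lem:fatou} in the coordinate $(w-w_2)/\gamma$, with $\alpha=\sigma$ and $S=cR^{-3}/|\gamma|\ge K^3$. In the coordinate given by $\Psi$, the map $\sigma$ is $z+1$, and $\sigma_j$ is $z+t_j+O(e^{-cS})$ with $t_j\in[-3,3]$. The sum in \eqref{eq:newton} is then Newton's interpolation polynomial for $G$ with nodes $z,\dots,z+K-1$, evaluated at $z+t_j$. Since $G$ is holomorphic on a disk of radius $cS$ in this coordinate, the error in \eqref{eq:newton} is $O(e^{R-K})$ on a disk $D(w_2,cR^{-3})$.

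By Cauchy's estimate, $|\Delta G(w)|\le2K|\sigma(w)-w|\sup_{D(w,1/K)}|G|$. Iterating, for $1\le m\le K$ and at distance more than $1$ from $\partial\Pi$ we obtain the bound on $\Delta^mG$ in \eqref{eq:newton}, and also
$$|\Delta^m\id|\le e^{-(m-1)\kappa R/2}|\sigma-\id|.$$
As $\big|\binom tm\big|\le|t|(m+1)^3$ for $m\ge1$, the error in \eqref{eq:newton} is holomorphic and $O(e^R)$ on this region. Seen from a point of $\Pi'$, the small disk about $w_2$ has harmonic measure at least $e^{-C\theta R}$ in this region. If $C\theta<\kappa/8$, the two constants theorem gives \eqref{eq:newton}. Taking $G=\id$ gives \eqref{eq:parallel}.
\end{proof}

\subsection{The choice of a disk}

We may assume that $N=2n$. Put $U=\log^+\max_i|u_i|$, a subharmonic function.

\begin{lem}\label{lem:disk}
There are arbitrarily large $\Lambda$ and disks in $\D$ such that, after rescaling the disk affinely to $\D$ and renumbering the functions,
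\begin{description}
\item[(a)] $U\le C\Lambda$ on $\D$, and $\max_{|z|\le1/4}U-\max_{|z|\le1/8}U=\Lambda$;
\item[(b)] $\max_{|z|\le1/2}\big|\sum_{i\le n}b_iu_i\big|\ge e^{-C\Lambda}\max_i|b_i|$ for all $b_1,\dots,b_n\in\C$.
\end{description}
\end{lem}

\begin{proof}
Fix $\varrho<1$, and put $\lambda=31/32$, $\delta_j=\varrho\lambda^j$ and $r_j=\varrho-\delta_j$. Let $U_j^s(t)$ be the supremum of $U$ on $D(r_je^{it},s\delta_j)$, and let $a_j$ be the mean of $U_j^{1/16}$ over $t$. Inclusion of disks gives $U_{j+1}^{1/16}\le U_j^{1/8}$.

If $\varrho>(1+|z|)/2$ and $r_k\le|z|<r_{k+1}$, then $\lambda^ka_k\ge c(1-|z|)^2U(z)$. Hence $\max_k\lambda^ka_k\to\infty$ as $\varrho\to1$. Let this maximum be attained at $k=j+1$, and write $a=a_{j+1}$. As $\varrho\to1$ we have $j\to\infty$ and $a\delta_j\to\infty$. We estimate three means over $t$.

First, $a_j\le\lambda a$, so the mean of $U_j^{1/8}-U_j^{1/16}$ is at least $a/32$. Second, by the submean inequality, the mean of $U_j^{1/2}$ is at most $C$ times the mean of $U$ on $|z|=r_j+3\delta_j/4$. So it is at most $Ca_{j+50}\le Ca$. Third, let $W\not\equiv0$ be the Wronskian of $u_1,\dots,u_N$. By Cauchy's estimates,
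$$\log^+|W(r_je^{it})|\le NU_j^{1/2}(t)+C_N\log(2/\delta_j).$$
By Jensen's formula, the mean of $\log|W(r_je^{it})|$ is bounded below independently of $\varrho$. So the mean of $\log^+|1/W(r_je^{it})|$ is at most $CNa$ when $\varrho$ is close to $1$.

Consequently there is $t$ with
$$\Lambda:=U_j^{1/8}(t)-U_j^{1/16}(t)\ge c\Big(a+U_j^{1/2}(t)+\tfrac1N\log^+|1/W(r_je^{it})|\Big).$$
Rescale $D(r_je^{it},\delta_j/2)$ to $\D$. Then (a) holds, and the new Wronskian satisfies $|W(0)|\ge e^{-CN\Lambda}$.

Use the supremum norm on $|z|\le1/2$. Renumber successively so that, among the remaining functions, $u_k$ has the largest distance $e_k$ from the span of $u_1,\dots,u_{k-1}$. Then $e^{C\Lambda}\ge e_1\ge\dots\ge e_N$ and $|W(0)|\le C_Ne_1\cdots e_N$. Hence $e_n\ge e^{-C\Lambda}$. Given $b_1,\dots,b_n$, choose $k$ maximizing $3^k|b_k|$. The norm of $\sum b_iu_i$ is at least $(|b_k|-\sum_{i>k}|b_i|)e_k\ge3^{-n}e_n\max|b_i|/2$. This gives (b) for large $\Lambda$.
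\end{proof}

\subsection{A long rectangle}

Put $L=100/c_0$. In the next proof we fix absolute constants $\varepsilon$, $\theta$, $\delta$, in this order, each sufficiently small in terms of the preceding ones. We put $\kappa=\varepsilon/2$, and require that $\theta<1/10$ be admissible in Lemma \ref{lem:flow} for both $\kappa/2$ and $\kappa/11$.

\begin{lem}\label{lem:rectangle}
In the situation of Lemma \ref{lem:disk} there is $R\in[c\Lambda,C\Lambda]$ with the following property. Put
$$\ell=\theta R,\qquad\Pi=\{|\re w|<\ell,\ |\im w|<L\},\qquad I=[0,\ell/8]+i\pi.$$
There are a holomorphic map $\chi:\Pi\to D(0,3/5)$ and a number $a$ with $0<|a|\le e^{CR}$ such that $\chi(I)$ has diameter at least $c$ and
$$u_i\circ\chi=ae^{\psi_i},\qquad\psi_i(w)=w+\mathrm i\omega_i+O(e^{-\kappa R}),\qquad\omega_i\in[0,2\pi).$$
Every $\psi_i$ is a symmetry of $\Phi(w)=B(ae^w)$.
\end{lem}

\begin{proof}
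\emph{Step 1: a coordinate near a point of maximum modulus.} The function $m(x)=\max_{|z|\le e^x}U$ is convex, and its slope lies between $\Lambda$ and $C\Lambda$ on $[\log\frac14,\log\frac34]$. So for small $r>0$ there is $x\in[\log\frac14,\log\frac12]$ such that the slope varies by at most $Cr\Lambda$ on $[x-r,x+r]$. Let $\nu$ be a slope at $x$. Let $u_0$ be one of the $N$ functions, and $z_*$ a point, with $|z_*|=e^x$ and $|u_0(z_*)|=M:=e^{m(x)}$.

Use the coordinate $z=z_*e^{\zeta/\nu}$ for $|\zeta|<R:=r\nu$, and put $G_i=u_ie^{-\zeta}/M$. If $r$ is a small absolute multiple of $\delta$, then
\begin{equation}\label{eq:envelope}
|G_i|\le e^{\delta R}\ \text{ for all }i,\qquad|G_0(0)|=1.
\end{equation}

\emph{Step 2: the function $V_i=G_0G_i'-G_iG_0'$ satisfies $|V_i|\le e^{-\varepsilon R}$ on $D(0,R/2)$.} Let $\zeta$ be good for $G_0$, in the sense of Lemma \ref{lem:good}. The image under $u_0$ of any disk of radius $10$ in $D(\zeta,100)$ contains a circle centered at $0$. By \eqref{eq:max}, each such disk contains a point where $|u_i|\ge|u_0|$. In particular $|G_i|\ge e^{-2\sqrt\delta R}$ somewhere in $D(0,R/2)$.

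Suppose that the claim fails. Then Lemma \ref{lem:good} applies with $\eta=\varepsilon$ to $G_0$, $G_i$ and $V_i$, and for small $\varepsilon$ some point $\zeta$ is good for all three. On $D(\zeta,100)$ put $H=\log(u_i/u_0)$. By the preceding argument, used in both directions, $\re H$ has a zero in every disk of radius $10$ in $D(\zeta,100)$. On the other hand $H'=V_i/(G_0G_i)$, so $H'(\zeta)\ne0$ and $|H'/H'(\zeta)-1|<1/100$. Hence $\re H$ cannot vanish in both of the disks of radius $10$ centered at $\zeta\pm50|H'(\zeta)|/H'(\zeta)$. This contradiction proves the claim.

\emph{Step 3: an inverse branch of $\log u_0$.} Let $P$ be a Taylor polynomial of $u_0/M$, of degree at most $CR$, with $|P-u_0/M|\le e^{-2R}$ on $D(0,R/2)$. Let $Q$ be the set of good points for $G_0$, with $\eta=\delta$. It has area at least $cR^2$, and on it $|P'/P|\ge1/2$ and $\big|\log|P|\big|\le R/4$.

Let $k(w)$ be the number of $\zeta\in Q$ with $P(\zeta)=e^w$. The integral of $k$ over $\{|\re w|\le R/4,\ 0\le\im w<2\pi\}$ is at least $cR^2$, and $k\le CR$. So $k\ge cR$ on a set of area at least $cR$. Since $P$ has at most $CR$ critical points, averaging over this set gives $w_0$ such that $k(w_0)\ge cR$ and at most $C\theta R$ critical points, counted with multiplicity, satisfy $\big|\log|P|-\re w_0\big|\le2\ell$. The constants here do not depend on $\theta$ or $\delta$.

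The surface $\{(w,\zeta)\in2\Pi\times\C: P(\zeta)=e^{w_0+w}\}$ is a finite branched covering of $2\Pi$ with total ramification at most $CL\theta R$. So all but $2CL\theta R$ of its sheets are graphs of holomorphic functions $\chi$ on $2\Pi$. For small $\theta$, at least $cR$ of these functions satisfy $\chi(0)\in Q$. Together they take each value at most $CL$ times. Hence one of them satisfies
$$\iint_{\{|\chi|<R/2\}}|\chi'|^2\le CR.$$
It is univalent on disks of radius one. By Koebe's one-quarter theorem, at a point $w\in\frac32\Pi$ with $|\chi(w)|\le R/4$, the number $|\chi'(w)|^2$ is at most $C$ times the part of this integral over $D(w,1)$. Join $0$ to $w$ by a horizontal and a vertical segment. The Cauchy--Schwarz inequality shows that the image of this path stays in $D(0,R/4)$ and has length at most $C\sqrt\theta R$.

Now $u_0\circ\chi(w)=Me^{w_0+w}(1+O(e^{-R}))$ on $\frac32\Pi$. After precomposing $\chi$ with a map $O(e^{-R})$-close to the identity, we have $u_0\circ\chi=ae^w$ on $\Pi$, where $a=Me^{w_0}$.

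\emph{Step 4: conclusion.} Since $\chi(0)$ is, up to this correction, a good point, on $\chi(\Pi)$ we have
$$|G_0|\ge e^{-C(\sqrt\delta+\sqrt\theta)R}\ge e^{-\varepsilon R/10}.$$
By Step 2 and the identity $(u_i/u_0)'=V_i/G_0^2$, the quotient $u_i/u_0$ is within $e^{-\kappa R}$ of a constant on $\chi(\Pi)$. By \eqref{eq:max} this constant has modulus at least $1-O(e^{-\kappa R})$. Then $u_i\circ\chi$ also covers a circle, and \eqref{eq:max} shows that the modulus is $1+O(e^{-\kappa R})$. This gives the $\psi_i$, and $\Phi\circ\psi_i=B\circ u_i\circ\chi=B\circ u_0\circ\chi=\Phi$.

Finally, $\re\chi(i\pi)\le\re w_0+\sqrt\delta R+O(1)$, while \eqref{eq:envelope} gives $\re\chi(\ell/8+i\pi)\ge\re w_0+\ell/8-\delta R$. So $\chi(I)$ has diameter at least $\ell/16$ in the coordinate $\zeta$, and at least $c$ in the coordinate $z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}

Suppose that the theorem is false. Then we have the above situation for a sequence $n\to\infty$, and for each $n$ we may take $R$ as large as we please. We prove the following.

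\medskip\noindent\textbf{Claim.} \emph{For each fixed $A>0$ and all large $n$, there are $b_1,\dots,b_n$ with $\max|b_i|=1$ and $\big|\sum b_ie^{\psi_i}\big|\le e^{-AR}$ on $I$.}

\medskip
The claim finishes the proof. Indeed, $\sum b_iu_i$ is bounded by $e^{CR}$ in $\D$, and by $e^{(C-A)R}$ on the curve $\chi(I)$. By the two constants theorem it is at most $e^{(C-cA)R}$ on $|z|\le1/2$. For large $A$ this contradicts Lemma \ref{lem:disk}(b).

Let $k=\lfloor\sqrt n\rfloor$. Renumber $u_1,\dots,u_n$ so that $\omega_1\le\dots\le\omega_k$ and $\vartheta:=\omega_k-\omega_1\le2\pi/k$. The maps $\psi_i$ and $T(w)=w+2\pi i$ are symmetries of $\Phi$. The compositions of them and their inverses which appear below are defined on $\frac34\Pi$. We apply Lemma \ref{lem:flow} on that rectangle, so its conclusions hold on $\frac23\Pi$.

\medskip\emph{Case 1: $\vartheta\le e^{-\kappa R/10}$.} The symmetries $\sigma_j=\psi_1^{-1}\circ\psi_j$, $j\le k$, are within $e^{-\kappa R/11}$ of the identity. If $|\sigma_2-\id|<e^{-R^2}$ on $I$, then $e^{\psi_2}-e^{\psi_1}$ is the required combination. Otherwise apply \eqref{eq:newton} to $G=e^{\psi_1}$. On $I$, the $k$ functions $e^{\psi_j}=G\circ\sigma_j$ lie within $e^{-(A+1)R}$ of the span of the $\Delta^mG$ with $m<m_0$, where $m_0$ depends only on $A$. For $k>m_0$ the claim follows.

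\medskip\emph{Case 2: $\vartheta>e^{-\kappa R/10}$.} Put $A'=A+1$. For $\psi\in\{\psi_1,\dots,\psi_n\}$ let
$$\tau=\psi^{-1}\circ T^{-1}\circ\psi\circ T,\qquad\xi=\tau-\id=O(e^{-\kappa R}).$$
We show that, for large $n$,
\begin{equation}\label{eq:jump}
|\xi|<e^{-A'R}\quad\text{on }[-\ell/4,\ell/4].
\end{equation}

Suppose instead that, along a subsequence, $|\xi(x_0)|\ge e^{-A'R}$ at a point $x_0$ of this interval. Let $\alpha=\psi_1^{-1}\circ\psi_k$, so that $\alpha(w)=w+i\vartheta+O(e^{-\kappa R})$. Then
$$\alpha^{-1}\circ\tau\circ\alpha-\id=(\xi\circ\alpha)\big(1+O(e^{-\kappa R})\big).$$
Apply \eqref{eq:parallel}, with $\kappa/2$, to the two symmetries $\tau$ and $\alpha^{-1}\circ\tau\circ\alpha$. Both displacements are at most $1$, and each is at least $e^{-A'R}/2$ somewhere. We obtain a real number $b$ with $\big|\log|b|\big|\le2A'R$ such that
\begin{equation}\label{eq:quasi}
\xi\circ\alpha=b\,\xi\big(1+O(e^{-\kappa R/4})\big)+O(e^{-R^2})\quad\text{on }\tfrac23\Pi.
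\end{equation}
Since $1/\vartheta<e^{\kappa R/10}$, the errors remain negligible after $O(1/\vartheta)$ iterations of $\alpha$ or $\alpha^{-1}$. Put $y=-\vartheta^{-1}\log|b|$. Iterating \eqref{eq:quasi} $\lfloor1/\vartheta\rfloor$ times from $x_0$, in the direction in which $|\xi|$ grows, and using $|\xi|\le1$, we find that $|y|\le2A'R$. The function $Y(w)=\xi(w)e^{-iyw}$ therefore satisfies
\begin{equation}\label{eq:Y}
Y\circ\alpha=\pm Y\big(1+O(e^{-\kappa R/4})\big)+O(e^{-R^2/2}).
\end{equation}

Let $m(x)$ be the maximum of $|Y|$ on $\{\re w=x,\ |\im w|\le L/2\}$. Then $m\le e^{CA'R}$ and $m(x_0)\ge e^{-A'R}$. Choose $x_1\in[-\ell/2,\ell/2]$ maximizing $m(x)e^{-K_0|x-x_0|}$. If the constant $K_0$ is large in terms of $A'$, then $|x_1-x_0|\le\ell/8$. The functions $Y(x_1+w)/m(x_1)$ are then bounded, uniformly in $n$, on the square $|\re w|,|\im w|<L/2$. Since $\vartheta\to0$, iteration of \eqref{eq:Y} shows that every limit function is invariant under vertical translations and has modulus one on $\re w=0$. So every limit is a nonzero constant. Thus
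$$\xi(x_1+w)=\gamma e^{iyw}(1+o(1))\quad\text{for }|w|\le L/4,$$
with $\gamma\ne0$.

For each real $x$ with $|x|\le1$ there is a point $w$, with $\re w=x_1+x$ and $|\im w|\le\pi$, at which $|\Phi|$ attains its maximum on this vertical line. By \eqref{eq:max}, $\re\xi(w)\ge0$ and $\re\xi(\tau^{-1}(w))\le0$. The quotient of these two values of $\xi$ tends to $1$, because $y\xi\to0$. Hence $\cos(\arg\gamma+yx)\to0$ uniformly for $|x|\le1$, and so $y\to0$. Therefore $\xi=\gamma(1+o(1))$ on $D(x_1,L/4)$.

Now apply Lemma \ref{lem:fatou} to $\tau$ in the coordinate $(w-x_1)/\gamma$, with $S=L/(4|\gamma|)\to\infty$. By the choice of $L$, both $T$ and $\psi$ are admissible as $\beta$. In the new coordinate they are translations up to an error $Ce^{-cS}$. So their commutator $\tau$ moves $0$ by at most $Ce^{-cS}$. But $\tau$ is $z+1$ in this coordinate. This contradiction proves \eqref{eq:jump}.

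To finish, regard $G=\sum b_ie^{\psi_i}$, with $\max|b_i|=1$, as a function of $t=e^w$ on the annulus $e^{-\ell/4}\le|t|\le e^{\ell/4}$ slit along the positive axis. It is bounded by $ne^{\ell}$. Since $e^{\psi\circ T}=e^{\psi\circ\tau}$, its jump across the slit is at most $ne^{\ell-A'R}$ by \eqref{eq:jump}. Cauchy's formula writes $G$ as the sum of a power series in $t$, a power series in $1/t$, and the Cauchy integral of the jump. If $n>2m_0$, we can choose the $b_i$ so that the first $m_0$ coefficients of both series vanish. For $w\in I$ we have $t\in[-e^{\ell/8},-1]$, and hence
$$|G|\le Cne^{\ell}\big(e^{-m_0\ell/8}+e^{\ell-A'R}\big).$$
For $m_0$ large in terms of $A$, this is at most $e^{-AR}$. The claim and the theorem are proved.\qed

\medskip
We record a first consequence.

\begin{lem}\label{lem:poincare}
Let $g$ be transcendental entire, and let $\Theta$ be a nonconstant entire function with $\Theta(\lambda z)=g(\Theta(z))$. Then $\Theta$ is not invariant under any affine map $az+b$ with $b\ne0$.
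\end{lem}

\begin{proof}
By \eqref{eq:polya}, $|\lambda|>1$ and $\Theta$ has infinite order. Suppose that $\Theta(az+b)=\Theta(z)$. Then $g^n\circ\Theta(z)=\Theta(\lambda^nz)$ is invariant under $az+\lambda^{-k}b$ for all $0\le k\le n$. So it has the period $t_n=(\lambda^{1-n}-\lambda^{-n})b$, which is nonzero and tends to $0$. By Theorem \ref{thm:rank}, the functions $\Theta(z+jt_n)$, $0\le j\le d_0$, are linearly dependent. Passing to divided differences and letting $n\to\infty$, we see that $\Theta,\Theta',\dots,\Theta^{(d_0)}$ are linearly dependent. So $\Theta$ has finite order, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{The rank of a pair}

Let $u$ and $v$ be nonconstant entire functions. For $z\in\C$ let $\G(z)$ be the set of germs $v\circ x$, where $x$ is a holomorphic germ at $z$ with $u\circ x=\id$. The \emph{rank} of $(u,v)$ is the supremum over $z$ of the dimension of the span of $\G(z)$.

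\begin{lem}\label{lem:criterion}
Suppose that $B\circ v=A\circ u$ with $A,B$ nonconstant entire functions, and that for every $k$ there are arbitrarily large $s$ with
$$M(s,A)\ge M\big(\exp\exp M(s^k,u),B\big).$$
Then $(u,v)$ has rank at most $d_0$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_N$ be inverse branches of $u$ on a disk, such that the $v\circ x_i$ are linearly independent. Let $X$ be the Riemann surface of their simultaneous unbranched continuation, with projection $\varphi:X\to\C$. On $X$ we have $B\circ v\circ x_i=A\circ\varphi$. If the universal covering of $X$ is $\C$, Theorem \ref{thm:rank}(b) applies. So let $X$ be hyperbolic. We estimate its hyperbolic metric by the length--area argument behind Theorem \ref{thm:gross}. In this proof constants may depend on the branches, but not on $s$.

Choose an arc $\{r_0e^{it}:t\in J\}$ in the disk, on which $|x_i|\le R_0$ for all $i$. Put $R=s^{k_0}$, with $k_0$ large. Continue $x_i$ outwards along the rays from this arc up to modulus $2s$, stopping if $|x_i|$ reaches $R$. Only finitely many rays are obstructed earlier, by a critical point of $u$. The continued function is injective, since $u\circ x_i=\id$. If $J_i$ is the set of $t$ for which $|x_i|$ reaches $R$, the Cauchy--Schwarz inequality in logarithmic coordinates gives
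$$|J_i|\le2\pi\log(2s/r_0)/\log(R/R_0)<|J|/(2N).$$
Injectivity also gives $\iint|x_i'|^2\le\pi R^2$. So there is a ray along which all $x_i$ continue up to modulus $2s$, with $|x_i|<R$ and $\int\sum|x_i'|^2\le CR^2$.

Starting from this ray, continue once around the circles $|z|=\rho$, $s<\rho<2s$. In the same way, the values of $\log\rho$ for which $|x_i|$ reaches $R^2$ have measure at most $4\pi^2/\log R$. So there is a circle along which all $x_i$ continue, with $|x_i|<R^2$ and $\int\sum|x_i'|^2\le CR^4$.

Let $M=M(2R^2,u)$. At each point of these paths, the inverse function theorem extends $x_i$ to a disk of radius $c|u'(x_i)|^2/M=c/(M|x_i'|^2)$. So the hyperbolic density of $X$ there is at most $CM\sum|x_i'|^2$. With $k=7k_0$, the paths lie within hyperbolic distance
$$CR^4M\le\tfrac13M(s^k,u)$$
of a fixed base point. At some point of the circle we have $|A\circ\varphi|\ge M(s,A)$. For $s$ as in the hypothesis, this gives $|v\circ x_1|\ge\exp\exp M(s^k,u)$ there. Lift to the universal covering $\D$, where a point at distance $d$ from $0$ satisfies $1-|z|\ge e^{-d}$. Then hypothesis (a) of Theorem \ref{thm:rank} holds, and $N\le d_0$.
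\end{proof}

Suppose now that $(u,v)$ has finite rank $d$. A disk $D$ is \emph{regular} if every germ in $\G(z)$, for every $z\in D$, extends holomorphically to $D$. Let $E(D)$ be the span of these extensions, and let $\Omega$ be the union of the regular disks.

\begin{lem}\label{lem:system}
\begin{description}
\item[(a)] The spaces $E(D)$ have dimension $d$, and so form a local system $E$ on $\Omega$. The set $\C\setminus\Omega$ contains no nondegenerate continuum, and it is finite if $u$ is a polynomial.
\item[(b)] Let $\G^*$, $\Omega^*$, $E^*$ belong to a second pair of the same rank. Let $H$ be a nonconstant entire function with $\G(z)\subset\G^*(H(z))\circ H$ whenever $H'(z)\ne0$. Then $H$ maps its noncritical points in $\Omega$ into $\Omega^*$, and $E$ is the pullback of $E^*$ by $H$.
\end{description}
\end{lem}

\begin{proof}
Let $\Omega^0$ be the open set of points $z$ at which $\G(z)$ spans a space of dimension $d$. Then $\Omega^0\subset\Omega$, because near such a point every germ is a linear combination of $d$ fixed ones. By Theorem \ref{thm:gross}, $\Omega^0$ contains almost every ray from each of its points. So it is dense, and its complement contains no nondegenerate continuum. If $u$ is a polynomial, this complement consists of critical values.

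Let $D$ be regular. By Theorem \ref{thm:gross} again, the extension of a germ belongs to $\G(z)$ for $z$ in a dense open subset of $D$. So any finitely many extensions belong to a common $\G(z)$, and $\dim E(D)\le d$. Equality holds since $D$ meets $\Omega^0$. This proves (a).

For (b), let $D$ be a regular disk on which $H$ is univalent. For $z\in D\cap\Omega^0$, comparing dimensions shows that $\G^*(H(z))\circ H$ spans $E(D)$. These points are dense in $D$. So every germ of $\G^*$ at a point of $H(D)$ belongs to $E(D)\circ(H|_D)^{-1}$, and the assertion follows.
\end{proof}

The Julia set of a transcendental entire function contains a nondegenerate continuum \cite{Bak75}. So it always meets $\Omega$.

Suppose that $\C\setminus\Omega$ is finite. We call the continuations in $\Omega$ of the germs of $\G$ the \emph{branches} of the pair. They are all continuations of one another, since the complement of a discrete set in the plane is connected. Let $\nu(a)\in\mathbb N\cup\{\infty\}$ be the order of the local monodromy of $E$ at $a\in\C$. In the situation of (b), the local monodromy of $E$ at $z$ is that of $E^*$ at $H(z)$, raised to the power $\deg_zH$.

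\subsection{The two alternatives}

From now on $h\circ f=g\circ h$, where $h$ is nonconstant, $g$ is transcendental, and $f,g$ are not both slow. For use in Section \ref{sec:B}, we allow $f$ to be any entire function which is neither constant nor affine. Polynomials count as slow. We write $\mu(r)=M(r,f)$.

\begin{lem}\label{lem:dichotomy}
At least one of the following holds.
\begin{description}
\item[(i)] For every $j$, the pair $(f^j,h)$ has rank at most $d_0$.
\item[(ii)] The function $f$ is not slow, and $(h,f^n)$ has finite rank for some $n$.
\end{description}
\end{lem}

\begin{proof}
Suppose first that for every $K$ there are arbitrarily large $r$ with $M(r,h)\ge\exp\exp\mu^K(r)$. Given $j$ and $k$, take $K$ large, take such an $r$, and put $s=\mu^j(2r)$. By \eqref{eq:polya},
$$M(s,h)\ge M(2r,g^j\circ h)\ge M\big(\tfrac1{10}M(r,h),g^j\big)\ge M\big(\exp\exp M(s^k,f^j),g^j\big).$$
Lemma \ref{lem:criterion}, applied to $g^j\circ h=h\circ f^j$, gives (i).

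Otherwise $M(r,h)\le\exp\exp\mu^K(r)$ for some $K$ and all large $r$. We claim that $\mu^l(r)\ge e^r$ for some $l$ and all large $r$. This is clear if $f$ is not slow. If $g$ is not slow, then by \eqref{eq:polya}, for a suitable $n$,
$$\exp\exp\exp r\le M(r,g^n\circ h)=M(r,h\circ f^n)\le\exp\exp\mu^{K+n}(r),$$
and the claim follows again. So $f$ is transcendental and, by \eqref{eq:iterates}, not slow. After increasing $K$ we have $M(r,h)\le\mu^K(r)$.

Hence there is $K'$, independent of $k$, such that $M(\exp\exp M(s^k,h),h)\le\mu^{K'}(s)$ for large $s$. With $s=\mu^K(r)$ and $n=K+K'+2$, we obtain from \eqref{eq:polya} and \eqref{eq:iterates}
$$M(s,g^n)\ge M(r,h\circ f^n)\ge\mu^{n-2}(r)=\mu^{K'}(s).$$
Lemma \ref{lem:criterion}, applied to $h\circ f^n=g^n\circ h$, gives (ii).
\end{proof}

\begin{lem}\label{lem:noti}
Alternative {\rm(i)} does not occur.
\end{lem}

\begin{proof}
Suppose that it does. Write $\G_j,\Omega_j,E_j,\nu_j$ for the data of $(f^j,h)$. If $f'(z)\ne0$ and $x$ is an inverse branch of $f^j$ at $z$, then $x\circ f^{-1}$ is an inverse branch of $f^{j+1}$ at $f(z)$. So $\G_j(z)\subset\G_{j+1}(f(z))\circ f$. The ranks are therefore nondecreasing, and they are constant for $j\ge j_0$, say. By Lemma \ref{lem:system}(b), $E_j$ is the pullback of $E_{j+1}$ by $f$ for $j\ge j_0$.

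On the other hand, outside a discrete set every inverse branch of $f^j$ has the form $f\circ x$, with $x$ an inverse branch of $f^{j+1}$. Since $h\circ f\circ x=g\circ(h\circ x)$, we get $\Omega_{j+1}\subset\Omega_j$.

Take a disk $D\subset\Omega_{j_0}$ which meets $\mathcal J(f)$, and let $a\notin\Omega_j$. For large $i$ we have $a\notin\Omega_{j_0+i}$, so all $a$-points of $f^i$ in $D$ are multiple. The iterates are not normal in $D$. By Theorem \ref{thm:normal}, $\C\setminus\Omega_j$ has at most two points.

The branches for $j$ are the images under $g$ of the branches for $j+1$, so $\nu_j(a)$ divides $\nu_{j+1}(a)$. As $E_{j_0}$ has no monodromy in $D$, the $a$-points of $f^i$ in $D$ have multiplicity at least $\nu_j(a)$ for large $i$. Theorem \ref{thm:normal} gives $\sum_a(1-1/\nu_j(a))\le1$.

The set $\Sigma=\{a:\nu_j(a)>1\}$ is thus independent of $j$ for large $j$. By the pullback relation, $f(\Sigma)\subset\Sigma$, and $\nu_{j+1}(f(z))$ divides $\deg_zf$ for $z\in f^{-1}(\Sigma)\setminus\Sigma$. Define $\pi$ as follows.
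\begin{itemize}
\item If $\Sigma=\emptyset$, let $\pi=\id$.
\item If $\Sigma=\{a\}=f^{-1}(a)$, let $\pi(z)=a+e^z$.
\item If $\Sigma=\{a\}\ne f^{-1}(a)$, then $\nu_j(a)$ is bounded, and so eventually equal to some $\nu$. Let $\pi(z)=a+z^\nu$.
\item If $\Sigma$ has two points, both have order $2$. Let $\pi$ be an affine image of $\cos z$ with critical values $\Sigma$.
\end{itemize}
In each case $f\circ\pi=\pi\circ\tilde f$ for an entire function $\tilde f$, and the pullback $\tilde E_j$ of $E_j$ by $\pi$ has no monodromy. The pulled back branches $b$ satisfy $g^j\circ b=h\circ\pi$, so their singularities are removable. Thus $\tilde E_j$ is a space of entire functions, and $\tilde E_j=\tilde E_{j+1}\circ\tilde f$. A fixed nonconstant element of $\tilde E_j$ therefore factors through $\tilde f^i$ for every $i$. So the valence of $\tilde f^i$ on any given disk is bounded independently of $i$.

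This forces $\tilde f$ to be affine. Otherwise take a small disk meeting $\mathcal J(\tilde f)$, whose closure contains no point with finite backward orbit, and two disjoint subdisks meeting $\mathcal J(\tilde f)$. Some iterate $\tilde f^l$ maps both subdisks over the disk, and then $\tilde f^{li}$ has valence at least $2^i$ there.

Since $f$ is not affine, comparing growth in $f\circ\pi=\pi\circ\tilde f$ shows that $\pi$ is one of the two periodic maps above and that $|\tilde f'|>1$. Move the fixed point of $\tilde f$ to $0$. Then $\Theta=h\circ\pi$ is periodic and satisfies $\Theta(\lambda z)=g(\Theta(z))$ with $\lambda=\tilde f'$. This contradicts Lemma \ref{lem:poincare}.
\end{proof}

\subsection{End of the proof}

We now know that (ii) holds. In particular $f$ is transcendental and not slow. Write $\G_n,\Omega_n,E_n,\nu_n$ for the data of $(h,f^n)$. If $g'(z)\ne0$ and $x$ is an inverse branch of $h$ at $z$, then $f\circ x\circ g^{-1}$ is an inverse branch of $h$ at $g(z)$. Hence
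$$\G_{n+1}(z)\subset\G_n(g(z))\circ g.$$
So the ranks are nonincreasing. Fix $n\ge1$ beyond which they are finite and constant. Since $\G_{n+j}(z)=f^j\circ\G_n(z)$, we also have $\Omega_n\subset\Omega_{n+j}$ for all $j\ge0$.

Take a disk $D\subset\Omega_n$ which meets $\mathcal J(g)$. By Lemma \ref{lem:system}(b), $g^j$ maps its noncritical points in $D\subset\Omega_{n+j}$ into $\Omega_n$, and $E_{n+j}$ is the pullback of $E_n$ by $g^j$. As in the previous proof, Theorem \ref{thm:normal} shows first that $\C\setminus\Omega_n$ has at most two points, and then that
$$\sum_a\big(1-1/\nu_n(a)\big)\le1.$$
So either there is at most one point with $\nu_n>1$, or there are two, both of order $2$. Each of them is a ramified value of $g$, because all its preimages in $\Omega_{n+1}$ are critical.

The orbifold $(\C,\nu_n)$ therefore has universal covering $z^\nu$, $e^z$ or $\cos z$, up to affine maps. Its deck group is respectively finite cyclic, infinite cyclic or infinite dihedral. The branches of $(h,f^n)$ form a connected covering of $\Omega_n$. Fill in the punctures at which this covering has finite degree over a point of $\C\setminus\Omega_n$, and call the result $\pi:Y\to\C$. Then $Y$ is the quotient of $\C$ by a subgroup of the deck group. Listing the subgroups, either $Y=\C$ and $\pi$ is elementary, or $Y=\C^*$ and $\pi$ is $t^m+t^{-m}$ up to normalization. If $g$ has no ramified value, then $\pi$ is an isomorphism.

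Let $p$ assign to each branch its value at its base point. Since $h\circ p=g^n\circ\pi$, the function $p$ is holomorphic on all of $Y$. For $z$ outside a discrete set, let $q(z)\in Y$ be the germ $f^n\circ x$, where $x$ is the inverse branch of $h$ with $x(h(z))=z$. Then
$$\pi\circ q=h,\qquad p\circ q=f^n.$$
A small punctured disk about an excluded point $z_0$ is mapped by $q$ into one component of the preimage of a punctured disk about $h(z_0)$. This component has finite degree, since it contains a closed curve whose projection winds around $h(z_0)$. So $q$ extends holomorphically to $\C$.

If $Y=\C^*$, replace $\pi$, $p$, $q$ by $\pi\circ\exp$, $p\circ\exp$, $\log q$. In all cases $p$ and $q$ are now entire and $\pi$ is elementary. Finally $g^n\circ\pi=h\circ p=\pi\circ q\circ p$. This proves Theorem \ref{thm:A}.\qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

The passage from a local conjugacy to a pair of global semiconjugacies goes back to Buff and Epstein \cite{BE07} and Inou \cite{Ino11}. We give the short argument in the form we need.

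\begin{lem}\label{lem:cover}
Under the hypotheses of Theorem \ref{thm:B}, there is an entire function $F$, neither constant nor affine, which is semiconjugate to both $f$ and $g$.
\end{lem}

\begin{proof}
The irreducible germs of analytic curves in $\C^2$ form a complex manifold of dimension one, with charts given by normalization. The map $(f,g)$ induces a holomorphic self-map $F$ of it. Let $y_j$ be the germ of the graph of $\psi$ at $z_j$, and let $Y$ be the component containing $y_0$. Then $F(y_{j+1})=y_j$, and $y_0$ is a repelling fixed point of $F$. In particular $F(Y)\subset Y$. The coordinates define nonconstant holomorphic functions $h_1,h_2$ on $Y$ with
$$h_1\circ F=f\circ h_1,\qquad h_2\circ F=g\circ h_2.$$
So $Y$ is not compact, and by the Schwarz lemma it is not hyperbolic. Hence $Y=\C$ or $Y=\C^*$.

Since $z_j\to z_0$, we have $y_j\in Y$ for large $j$, and therefore for all $j$. As $y_1\ne y_0=F(y_1)$, the map $F$ is not injective on $Y$. If $Y=\C$ we are done. If $Y=\C^*$, lift $F$ by the exponential, keeping a fixed point over $y_0$. The lift is not affine, by Lemma \ref{lem:poincare} applied to the periodic function $h_1\circ\exp$.
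\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Section \ref{sec:A} to the semiconjugacy from $F$ to one of $f,g$ which is not slow. It shows that $F$ is transcendental and not slow. So Theorem \ref{thm:A} applies to both semiconjugacies. The exponent in Theorem \ref{thm:A} can be increased, by composing $p$ on the left with an iterate of $F$. We thus obtain
$$F^m=p_1\circ q_1=p_2\circ q_2,$$
where $q_1\circ p_1$ is a lift of $f^m$ and $q_2\circ p_2$ is a lift of $g^m$. Put $p=q_1\circ p_2$ and $q=q_2\circ p_1$. Then
$$p\circ q=q_1\circ F^m\circ p_1=(q_1\circ p_1)^2,\qquad q\circ p=q_2\circ F^m\circ p_2=(q_2\circ p_2)^2.$$
These are lifts of $f^{2m}$ and $g^{2m}$. If there are no ramified values, both elementary maps are the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $\Gamma$ be the repeller of $f$. After passing to iterates, it contains a fixed point $z_0$, with multiplier $\lambda$. The set $\Gamma$ is perfect and the iterated preimages of $z_0$ are dense in it. So it contains a homoclinic orbit $\{z_j\}$.

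We check that $\Gamma$ is not linear. Let $\Theta$ be the entire function with $\Theta(0)=z_0$, $\Theta'(0)=1$ and $\Theta(\lambda w)=f(\Theta(w))$. If $\Gamma$ were linear, we could take the local inverse of $\Theta$ as the chart at $z_0$. For large $j$ we have $z_j=\Theta(w_j)$ with $w_j\ne0$ small, and $f^j$ is affine near $z_j$ in this chart. That is, $\Theta(\lambda^jw)=\Theta(\alpha(w))$ for an affine $\alpha$ with $\alpha(w_j)=0$. So $\Theta$ is invariant under the affine map $\lambda^j\alpha^{-1}$, which moves $0$. This contradicts Lemma \ref{lem:poincare}. The same argument applies to the repeller of $g$.

By Theorem \ref{thm:sullivan}, the conjugacy extends near $z_0$ to a conformal or anticonformal map $\psi$. Replacing $g(z)$ by $\overline{g(\bar z)}$ if necessary, we may assume that $\psi$ is holomorphic. Near $z_j$, define $\psi$ as the branch of $g^{-j}\circ\psi\circ f^j$ which agrees with the conjugacy on $\Gamma$. For large $j$ this coincides with the original $\psi$, because $\Gamma$ is perfect. So Theorem \ref{thm:B} applies. The last assertion follows from \cite{BW98}, since a function has a wandering domain if and only if its iterates do.
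\end{proof}

\end{document}
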